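\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\gi}{\operatorname{girth}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\ess}{\mathrm{ess}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\title{The Akemann-Ostrand property for certain doubles of free groups and Gromov monster groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

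\begin{document}
\maketitle

\begin{abstract}
Every bi-exact group has the Akemann-Ostrand property. We prove that the converse is false, even for finitely generated exact groups. The example is the double of a free group along a subgroup whose Schreier graph contains an expander with large girth. Its two-sided regular representation is tempered modulo the compact operators, but the resulting extension has no completely positive lifting.

We also show that certain Gromov monster groups have the Akemann-Ostrand property, with a completely positive lifting, although they are not exact. Thus the Akemann-Ostrand property implies neither of the two conditions that define bi-exactness.
\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{Akemann-Ostrand property} says that the left and right translations of a countable group $\Ga$ become independent at infinity. Let $U$ be the representation of $\Ga\times\Ga$ on $l^2(\Ga)$ given by $U(a,b)\delta_g=\delta_{agb^{-1}}$. The requirement is that $U$ induce a $*$-homomorphism
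\begin{equation}\label{aomap}
C^*_r(\Ga)\otimes_{\min}C^*_r(\Ga)\to \B(l^2(\Ga))/\K(l^2(\Ga)).
\end{equation}
Akemann and Ostrand \cite{AO} proved this for free groups. Skandalis \cite{Sk} used the property to find $C^*$-algebras that are not $K$-nuclear. Ozawa \cite{OzSolid} showed that if an exact group has it, then its von Neumann algebra is \emph{solid}: every diffuse subalgebra has injective relative commutant.

In practice the property is deduced from one of the stronger conditions below. We write $\Prob(\Omega)$ for the probability measures on a countable set $\Omega$.

\begin{definition}\label{maindef}
Let $\Ga$ be a countable group.
\begin{enumerate}[(i)]
\item $\Ga$ has \emph{property (AO)} if the $*$-homomorphism \eqref{aomap} exists.
\item $\Ga$ has \emph{property (AO$^+$)} if moreover \eqref{aomap} lifts to a unital completely positive map into $\B(l^2(\Ga))$.
\item $\Ga$ has \emph{property (S)} if there is a map $\mu:\Ga\to\Prob(\Ga)$ such that
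$$
\lim_{g\to\infty}\|\mu(agb^{-1})-a\mu(g)\|_1=0\quad\text{for all }a,b\in\Ga.
$$
\item $\Ga$ is \emph{bi-exact} if it is exact and has property (S).
\end{enumerate}
\end{definition}
\noindent
Bi-exact groups form the class $\mathcal{S}$ of Ozawa \cite{OzKurosh}, \cite[Chapter 15]{BO}. One has
$$
\text{bi-exact}\ \Longrightarrow\ \text{(S)}\ \Longrightarrow\ \text{(AO$^+$)}\ \Longrightarrow\ \text{(AO)},
$$
and for exact groups the first three conditions are equivalent \cite[Lemma 15.1.4]{BO}. The problem addressed here is whether (AO) implies bi-exactness. For related comparisons between these conditions see \cite{AD,BR,DP}. Earlier work falls into three groups.
\begin{itemize}
\item The standard examples of groups with (AO) are all bi-exact. They include lattices in rank one Lie groups \cite{Sk}, hyperbolic groups \cite{HG}, the group $\Z^2\rtimes SL(2,\Z)$ \cite{OzEx}, and finitely generated groups satisfying a strong enough classical small cancellation condition \cite{Oy}.
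\item Many rigidity theorems assume more than (AO). Examples are the theorems of Chifan--Sinclair \cite{CS}, Popa--Vaes \cite{PV} and Isono \cite{Is} on Cartan subalgebras. Bi-exactness is also known to be invariant under measure equivalence \cite{Sa}, and to depend only on the group von Neumann algebra \cite{DP}.
\item Ding and Peterson \cite{DP} defined bi-exactness for von Neumann algebras, and found solid algebras that are not bi-exact among Gaussian crossed products and $q$-Gaussian algebras. These examples do not decide the problem for groups.
\end{itemize}
\noindent
To the best of our knowledge, no group with (AO) was previously known to fail bi-exactness. Our main result shows that either half of Definition \ref{maindef} (iv) can fail. See Theorems \ref{aothe}, \ref{nolift} and \ref{monster} for more precise statements.

\begin{theorem}\label{main}
\begin{enumerate}[(i)]
\item There is a subgroup $H$ of a finitely generated free group $F$ such that the double $\Ga=F*_HF$ is exact and has property (AO), but does not have property (AO$^+$). In particular, $\Ga$ does not have property (S) and is not bi-exact.
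\item There is a finitely generated group that has property (S), and hence (AO$^+$), but is not exact.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{maincor}
Let $\Ga$ be the group in Theorem \ref{main} (i).
\begin{enumerate}[(i)]
\item The $C^*$-algebra generated by $U(\Ga\times\Ga)$ and $\K(l^2(\Ga))$ is a non-exact extension of the exact algebra $C^*_r(\Ga\times\Ga)$ by the compact operators.
\item The von Neumann algebra $L\Ga$ is a solid II$_1$ factor that satisfies condition (AO) of \cite{OzSolid}, but is not bi-exact in the sense of \cite{DP}.
\end{enumerate}
\end{corollary}

The method for part (i) of the theorem comes from the work of Willett and Yu \cite{WY} on expanders with large girth, which builds on ideas of Higson \cite{Hi}. They lift operators of finite propagation from such graphs to the covering trees. The lifting kills the \emph{ghost} operators, whose matrix entries vanish at infinity, and non-compact ghosts then obstruct the coarse Baum-Connes conjecture.

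We place an expander with large girth inside a Schreier graph of a free group. Its edges are labelled so irregularly that no non-compact ghost can be built from the group algebra with scalar coefficients. This gives (AO). With operator coefficients the difference between the expander and its covering trees becomes visible again, and this rules out (AO$^+$).

\subsection*{Outline of the paper}

Section \ref{graphsec} constructs the labelled graph and the subgroup $H$. Section \ref{ghostsec} contains the main estimate, which shows that the representation of $F$ on $l^2(H\backslash F)$ is tempered modulo the compact operators. Section \ref{aosec} deduces (AO) for the double, and Section \ref{liftsec} proves that (AO$^+$) fails. Section \ref{monsec} treats Gromov monster groups; its argument is geometric and does not use Section \ref{ghostsec}.

\section{Labelled graphs and their covers}\label{graphsec}

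This section produces the subgroup $H$. The properties needed later are collected in Proposition \ref{yprop}.

We identify a connected graph with its vertex set, equipped with the edge metric, and write $B(x,R)$ for the closed ball. A path is \emph{reduced} if it does not backtrack. A \emph{labelling} by a set $S$ assigns an element of $S\sqcup S^{-1}$ to each oriented edge, in such a way that reversing an edge inverts its label. It is \emph{reduced} if the edges leaving any one vertex have distinct labels.

Fix a sequence $(G_n)_{n\in\N}$ of finite, connected, bipartite, $6$-regular graphs which is an expander, and for which $\gi(G_n)\to\infty$ and $\operatorname{diam}(G_n)/\gi(G_n)$ is bounded. The bipartite graphs $X^{5,q}$ of Lubotzky, Phillips and Sarnak \cite{LPS} have these properties. The following is a case of \cite[Theorem 2.7]{Os}.

\begin{theorem}[Osajda]\label{osajda}
After passing to a subsequence, $\sqcup G_n$ has a reduced labelling by a finite set with the following property. If a reduced path in $G_n$ has length at least $\gi(G_n)/24$, then no other path in $\sqcup_m G_m$ has the same label. \qed
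\end{theorem}

We will refine this labelling so that short words also cannot be repeated at nearby places. The use of the Lov\'asz local lemma for such a purpose is due to Alon, Grytczuk, Ha{\l}uszczak and Riordan \cite{AGHR}, and a similar argument appears in \cite{Os}.

\begin{lemma}\label{colour}
Let $X$ be a connected graph of bounded degree. Its vertices have a colouring $c$ by finitely many colours with the following property. If $k\geq1$, and $(x_0,\dots,x_k)$ and $(y_0,\dots,y_k)$ are embedded paths with $d(x_0,y_0)\leq4k$ and $x_i\neq y_i$ for all $i$, then $c(x_i)\neq c(y_i)$ for some $i$.
\end{lemma}

\begin{proof}
Let $D\geq2$ bound the degrees, and put $K=4D^7$ and $L=(24K)^2$. Colour the vertices independently and uniformly with $L$ colours. To each pair of paths as in the statement associate the event that $c(x_i)=c(y_i)$ for all $i$, and call $k$ its length.

The graph with edges $\{x_i,y_i\}$ has $N\geq k+1$ vertices and at most $N/2$ components. The event therefore has probability at most $L^{-k/2}=(24K)^{-k}$. The number of events of length $k$ involving a given vertex is at most
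$$
2(k+1)\cdot D^k\cdot D^{4k+1}\cdot D^k\leq K^k.
$$
Give an event $E$ of length $k$ the weight $t_E=(4K)^{-k}$. The events involving a given vertex then have total weight at most $1/3$. As $E$ involves at most $4k$ vertices,
$$
t_E\prod_{E'}(1-t_{E'})\geq(4K)^{-k}(2/3)^{4k}\geq(24K)^{-k},
$$
where $E'$ ranges over the events sharing a vertex with $E$. By the local lemma \cite[Lemma 5.1.1]{AS}, any finite family of the events can be avoided. By compactness of the space of colourings, all of them can be avoided at once.
\end{proof}

\begin{definition}\label{hdef}
Choose distinct vertices $p_n,q_n\in G_n$, and join $q_n$ to $p_{n+1}$ by an edge for each $n$. We call these edges \emph{bridges}, and denote the resulting connected graph by $X$. Label the $G_n$ as in Theorem \ref{osajda}, and label all the bridges by one new letter. Now colour $X$ as in Lemma \ref{colour}, and replace the label $s$ of each positively labelled edge $(x,y)$ by $(s,c(x),c(y))$.

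This is a reduced labelling of $X$ by a finite set $S$. Let $F$ be the free group on $S$. Let $H$ be the subgroup formed by the labels of closed paths at a fixed vertex of $X$, and let $Y=H\backslash F$ be its Schreier graph.
\end{definition}

Since the labelling is reduced, $Y$ is obtained from $X$ by attaching trees to supply the missing edges (see \cite{St}). Thus a reduced path in $Y$ with both endpoints in $X$ lies in $X$, and every cycle in $Y$ lies in some $G_n$. For each $y\in Y$, the map $w\mapsto yw$ is a covering of $Y$ by the Cayley tree of $F$. Part (i) below says that these coverings are asymptotically faithful, in the terminology of \cite{WY}.

\begin{proposition}\label{yprop}
\begin{enumerate}[(i)]
\item Let $R>0$. For all but finitely many $y\in Y$, the map $w\mapsto yw$ is injective on the words of length at most $R$.
\item Let $k\geq1$. For all but finitely many $y\in Y$ the following holds: for each $w\in F$ of length $k$, there is at most one $x\in X\cap B(y,2k)$ with $xw\in X$.
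\item $H$ is malnormal in $F$, that is, $H\cap v^{-1}Hv=\{e\}$ for all $v\in F\setminus H$.
\end{enumerate}
\end{proposition}

\begin{proof}
If injectivity fails in (i), then $y$ is within distance $2R$ of a cycle of length at most $2R$. There are only finitely many such cycles.

For (ii), suppose that $x\neq x'$ both qualify. The paths with label $w$ starting at $x$ and $x'$ lie in $X$, and by (i) they are embedded unless $y$ belongs to a finite set. Their corresponding vertices are distinct, because $F$ acts on $Y$ by permutations. These vertices have the same colours, because the colours are recorded in $w$. As $d(x,x')\leq4k$, this contradicts Lemma \ref{colour}.

For (iii), we must show that an element $h\neq e$ fixes at most one point of $Y$. We may conjugate $h$ to be cyclically reduced. If $h$ fixes $y$ and $y'$, then the bi-infinite paths through them with label $\cdots hhh\cdots$ are reduced and periodic, so they lie in $X$.

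Let $n$ be the largest index such that the first path visits $G_n$. Either it stays in $G_n$, or it enters and leaves $G_n$ by the same bridge. In both cases it has a subpath in $G_n$ of length at least $\gi(G_n)$. The corresponding subpath of the second path has the same label, so it contains no bridge. By Theorem \ref{osajda} the two subpaths coincide, and hence $y=y'$.
\end{proof}

\section{Ghost operators and the quasi-regular representation}\label{ghostsec}

Let $\pi$ be the representation of $F$ on $l^2(Y)$ given by $(\pi(w)\xi)(y)=\xi(yw)$. Let $\rho$ be the regular representation on $l^2(F)$, given by the same formula. For $b\in\C[F]$ write $\|b\|_r=\|\rho(b)\|$, and write $\|b\|_2$ for the $l^2$-norm of its coefficients. The norm of an operator modulo the compact operators is denoted by $\|\cdot\|_{\ess}$, and multiplication by the characteristic function of a set $A$ by $\chi_A$. A unitary representation is \emph{tempered} if it is weakly contained in the regular representation.

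The goal of this section is the next theorem.

\begin{theorem}\label{tempered}
For every $b\in\C[F]$ we have $\|\pi(b)\|_{\ess}\leq\|b\|_r$.
\end{theorem}

Equivalently, every ghost in the $C^*$-algebra generated by $\pi(F)$ is compact. The uniform Roe algebra of $Y$ does contain non-compact ghosts, such as the Kazhdan projection of the expander $(G_n)$ (see \cite[Section 5]{WY}). So the theorem depends on the labelling as well as on the geometry.

We begin by lifting to the covering tree.

\begin{lemma}\label{liftlem}
Let $a\in\C[F]$ be supported on words of length at most $k$.
\begin{enumerate}[(i)]
\item For all but finitely many $y\in Y$, and all $\xi\in l^2(Y)$,
$$
\|\chi_{B(y,k)}\pi(a)\xi\|\leq\|a\|_r\,\|\chi_{B(y,2k)}\xi\|.
$$
\item If $\xi$ vanishes on the $k$-neighbourhood of $X$, then $\|\pi(a)\xi\|\leq\|a\|_r\|\xi\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\widetilde\xi(w)=\xi(yw)$ if $|w|\leq2k$, and $\widetilde\xi(w)=0$ otherwise. Then $(\pi(a)\xi)(yw)=(\rho(a)\widetilde\xi)(w)$ for $|w|\leq k$. By Proposition \ref{yprop} (i), $\|\widetilde\xi\|=\|\chi_{B(y,2k)}\xi\|$ for $y$ outside a finite set that does not depend on $\xi$. This proves (i).

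For (ii), decompose $\xi$ according to the components of $Y\setminus X$. Each summand stays in its own component when $\pi(a)$ is applied. Each component is a tree, so it lifts injectively to $F$, and on the summand this lifting turns $\pi(a)$ into $\rho(a)$.
\end{proof}

The next lemma is the main estimate. Like Haagerup's inequality \cite{Ha}, it treats one sphere of $F$ at a time.

\begin{lemma}\label{ghostlem}
Let $a\in\C[F]$ be supported on words of length at most $r$, where $r\geq1$. Let $c=\sum c_ww\in\C[F]$ be supported on words of length exactly $k\geq1$, and put $j=\lfloor k/r\rfloor$. Then
$$
\|\chi_X\pi(c)\chi_X\pi(a)^j\|_{\ess}\leq\|a\|_r^j\,\|c\|_2.
$$
\end{lemma}

\begin{proof}
Let $\xi\in l^2(Y)$ vanish on a finite set, chosen so large that no point within distance $2k$ of the support of $\xi$ is exceptional for Proposition \ref{yprop} (i) with $R=2k$, or for Proposition \ref{yprop} (ii). Put $\zeta=\pi(a^j)\xi$. For $x\in X$ put
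$$
m(x)=\sum_{w\,:\,xw\in X}|c_w|^2.
$$
The Cauchy-Schwarz inequality and Lemma \ref{liftlem} (i), applied to $a^j$, give
$$
|(\pi(c)\chi_X\zeta)(x)|^2\leq m(x)\|\chi_{B(x,k)}\zeta\|^2
\leq m(x)\|a\|_r^{2j}\|\chi_{B(x,2k)}\xi\|^2.
$$
(At exceptional points $x$ all three expressions vanish.) Summing over $x\in X$, we obtain
$$
\|\chi_X\pi(c)\chi_X\zeta\|^2\leq\|a\|_r^{2j}\sum_{y\in Y}|\xi(y)|^2\sum_{x\in X\cap B(y,2k)}m(x).
$$
By Proposition \ref{yprop} (ii), each $|c_w|^2$ occurs at most once in the inner sum. That sum is therefore at most $\|c\|_2^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tempered}]
Suppose that the inequality fails for $b$. After rescaling, $a=b^*b$ satisfies
$$
\theta:=\|a\|_r<1=\|\pi(a)\|_{\ess}.
$$
Say $a$ is supported on words of length at most $r$, where $r\geq1$. Choose a state on the Calkin algebra taking the value $1$ at $\pi(a)$. The GNS construction gives a representation of $\B(l^2(Y))$ that kills the compact operators, and a unit vector $\xi$ with $\pi(a)\xi=\xi$. We omit this representation from the notation.

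Put $\eta=\chi_X\xi$ and $\varphi(w)=\langle\pi(w)\eta,\eta\rangle$. For $c$ and $j$ as in Lemma \ref{ghostlem},
$$
\Big|\sum_wc_w\varphi(w)\Big|=|\langle\chi_X\pi(c)\chi_X\pi(a)^j\xi,\xi\rangle|\leq\theta^j\|c\|_2.
$$
Hence $\sum_{|w|=k}|\varphi(w)|^2\leq\theta^{2\lfloor k/r\rfloor}$, and so $\varphi\in l^2(F)$. By Godement's theorem \cite[Theorem 13.8.6]{Di}, a square-summable positive definite function is a coefficient of the regular representation. Thus $\eta$ generates a tempered representation of $F$. For every $j$ it follows that
$$
\|\eta\|^2=\langle\eta,\xi\rangle=\langle\pi(a)^j\eta,\xi\rangle\leq\theta^j,
$$
so $\chi_X\xi=0$.

The same argument applies to $waw^{-1}$ and $\pi(w)\xi$, and shows that $\chi_{Xw}\xi=0$ for every $w\in F$. The $r$-neighbourhood $N$ of $X$ is a finite union of sets $Xw$, so $\chi_N\xi=0$. Lemma \ref{liftlem} (ii) now gives the contradiction
$$
1=\|\pi(a)(1-\chi_N)\xi\|\leq\theta.
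$$
This proves the theorem.
\end{proof}

\section{The Akemann-Ostrand property for the double}\label{aosec}

Let $F_1$ and $F_2$ be two copies of $F$, and write $w_i$ for the copy of $w\in F$ in $F_i$. Put $\Ga=F_1*_HF_2$. In this section we prove the following, using only Theorem \ref{tempered} and the malnormality of $H$.

\begin{theorem}\label{aothe}
The group $\Ga$ has property (AO).
\end{theorem}

We need two standard ways of recognizing tempered representations. The first is a form of Ozawa's argument that (S) implies (AO$^+$); compare \cite[Lemma 15.1.4]{BO}.

\begin{lemma}\label{isomlem}
Let a group $\Sigma$ act on countable sets $D$ and $\Omega$, and assume that the diagonal action on $\Omega\times D$ is free. Let $U$ be the permutation representation on $l^2(D)$, and let $\mu:D\to\Prob(\Omega)$ be any map. Then there is a unital completely positive map $\Psi:C^*_r(\Sigma)\to\B(l^2(D))$ with $\Psi(\sigma)=U(\sigma)h_\sigma$, where $h_\sigma\in l^\infty(D)$ satisfies
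$$
|1-h_\sigma(g)|\leq\|\mu(\sigma g)-\sigma\mu(g)\|_1.
$$
\end{lemma}

\begin{proof}
The representation on $l^2(\Omega\times D)$ is a multiple of the regular one. Compress it by the isometry $\delta_g\mapsto\mu(g)^{1/2}\otimes\delta_g$. The result is $U(\sigma)h_\sigma$, where $h_\sigma(g)=\langle(\sigma\mu(g))^{1/2},\mu(\sigma g)^{1/2}\rangle$. The estimate follows from $\|p^{1/2}-q^{1/2}\|_2^2\leq\|p-q\|_1$.
\end{proof}

\begin{lemma}\label{indlem}
Let $U$ be a unitary representation of $\Sigma$ on $\Hi$, and let $\Sigma_0$ be a subgroup. Let $p$ be a projection that commutes with $U(\Sigma_0)$ and satisfies $pU(\sigma)p=0$ for $\sigma\notin\Sigma_0$. If the representation of $\Sigma_0$ on $p\Hi$ is tempered, then so is the representation of $\Sigma$ generated by $p\Hi$.
\end{lemma}

\begin{proof}
The second representation is induced from the first, and induction preserves temperedness.
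\end{proof}

Fix a faithful unital representation of the Calkin algebra of $l^2(\Ga)$ on a Hilbert space $\Hi$. We continue to write $U$ for the resulting representation of $\Ga\times\Ga$, and must show that it is tempered. For $A\subseteq\Ga$, let $P(A)$ be the image of $\chi_A$ in $\B(\Hi)$. Then $P(A)=0$ if $A$ is finite, and $U(\sigma)P(A)U(\sigma)^*=P(\sigma A)$.

Lemma \ref{isomlem} will be used in the following way. Say $\Sigma\leq\Ga\times\Ga$ preserves $D\subseteq\Ga$, and $q\leq P(D)$ is a $\Sigma$-invariant projection on whose range every $h_\sigma$ acts as the identity. Then $U(x)q=\Psi(x)q$ for $x\in\C[\Sigma]$, so the representation of $\Sigma$ on $q\Hi$ is tempered.

Let $f:\Ga\to F$ be the homomorphism with $f(w_i)=w$.

\begin{lemma}\label{shortlem}
For $i,j\in\{1,2\}$, the representation of $F_i\times F_j$ on $P(F_iF_j)\Hi$ is tempered.
\end{lemma}

\begin{proof}
Put $D=F_iF_j$, and $D_x=D\cap f^{-1}(x)$ for $x\in F$. The element $(a_i,b_j)$ maps $D_x$ onto $D_{axb^{-1}}$. Hence the strong sum $E=\sum_xP(D_x)$ is an invariant projection.

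Let $\mu(g)$ be the uniform measure on the vertices of the geodesic from $e$ to $f(g)$ in the Cayley tree of $F$. Then $\|\mu(a_igb_j^{-1})-a\mu(g)\|_1\to0$ as $|f(g)|\to\infty$. Apply Lemma \ref{isomlem} with $\Omega=F$, on which $F_i\times F_j$ acts through the first coordinate. Each $1-h_\sigma$ is a uniform limit of functions supported on finitely many $D_x$. So the representation on $(P(D)-E)\Hi$ is tempered.

If $i=j$, then each $D_x$ is a single point and $E=0$. If $i\neq j$, then
\begin{equation}\label{gy}
y=Hv\ \mapsto\ g_y:=v_i^{-1}v_j
\end{equation}
is a bijection from $Y$ to $D_e$, and $w_ig_yw_j^{-1}=g_{yw^{-1}}$. Thus the diagonal copy of $F$ acts on $l^2(D_e)$ by $\pi$. By Theorem \ref{tempered}, its representation on $P(D_e)\Hi$ is tempered. Lemma \ref{indlem} now shows that the representation of $F_i\times F_j$ on $E\Hi$ is tempered.
\end{proof}

\begin{proof}[Proof of Theorem \ref{aothe}]
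Each $g\in\Ga\setminus H$ is a product of syllables taken alternately from $F_1\setminus H$ and $F_2\setminus H$. Let $|g|$ be the number of syllables, and put $|g|=0$ for $g\in H$. Write $\Ga_m=\{g:|g|\leq m\}$, and define
$$
Q_{-1}=0,\qquad Q_m=\bigvee_{\sigma\in\Ga\times\Ga}P(\sigma\Ga_m),\qquad Q_\infty=\bigvee_mQ_m.
$$
These projections commute with $U$ and with all the $P(A)$. It suffices to prove temperedness on the range of $1-Q_\infty$ and on the range of each $Q_m-Q_{m-1}$.

Let $T$ be the Bass-Serre tree of $\Ga$, and let $o$ be the edge stabilized by $H$. Since $H$ is malnormal in $F$, the group $\Ga$ acts freely on the set $\Omega$ of reduced paths of length two in $T$.

\emph{The range of $1-Q_\infty$.} For $g\notin H$, the geodesic in $T$ that begins with $o$ and ends with $go$ contains $|g|$ members of $\Omega$. Let $\mu(g)$ be the uniform measure on them, and define $\mu$ arbitrarily on $H$. Two geodesics in a tree whose endpoints are at bounded distance agree outside a set of bounded size. Hence $\|\mu(agb^{-1})-a\mu(g)\|_1\to0$ as $|g|\to\infty$, and Lemma \ref{isomlem} applies.

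\emph{The range of $Q_0$.} Suppose $H\cap aHb^{-1}$ contains two distinct elements $g,g'$. Then $g'g^{-1}$ fixes both $o$ and $ao$. This forces $ao=o$, so $a\in H$, and then $b\in H$. Thus $P(H)U(\sigma)P(H)=0$ for $\sigma\notin H\times H$. As $P(H)\leq P(F_1)$, Lemma \ref{shortlem} shows that the representation of $H\times H$ on $P(H)\Hi$ is tempered. Now apply Lemma \ref{indlem}.

\emph{The range of $Q_m-Q_{m-1}$, for $m\geq1$.} Fix $i\in\{1,2\}$. Let $W$ be the set of elements with $m$ syllables, the first of which is in $F_i$. Their last syllables lie in $F_j$, where $j$ is determined by $i$ and the parity of $m$. Put
$$
p=P(W)(1-Q_{m-1}).
$$
The two spaces $p\Hi$, for $i=1,2$, generate $(Q_m-Q_{m-1})\Hi$ under $U$. So it suffices to check the hypotheses of Lemma \ref{indlem} for $p$ and $\Sigma_0=F_i\times F_j$.

For $\sigma\in\Sigma_0$ we have $\sigma W\subseteq W\cup\Ga_{m-1}$. Therefore $p$ commutes with $U(\Sigma_0)$.

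Any $\sigma\notin\Sigma_0$ can be written as $(a,b)\sigma_0$ with $\sigma_0\in\Sigma_0$ and $(a,b)\neq(e,e)$, where $a$ is trivial or has last syllable in $F_{3-i}$, and $b$ is trivial or has last syllable in $F_{3-j}$. Every element of $aWb^{-1}$ has $m+|a|+|b|>m$ syllables. Hence $pU(\sigma)p=0$.

Finally we show that the representation of $\Sigma_0$ on $p\Hi$ is tempered. If $m\leq2$, then $W\subseteq F_iF_j$ and Lemma \ref{shortlem} applies. Say $m\geq3$, and $(a,b)\in\Sigma_0$ fixes $g\in W$. Then $a$ fixes the vertices $F_i$ and $gF_j$ of $T$. These are at distance $m-1\geq2$, so $a=b=e$. Thus $\Sigma_0$ acts freely on $F_iWF_j$. Its representation on $l^2(F_iWF_j)$ is tempered, and so is its representation on $P(F_iWF_j)\Hi\supseteq p\Hi$.
\end{proof}

\section{Failure of the lifting property}\label{liftsec}

We now recover the expander by allowing operator coefficients. The test vectors are of the kind used by Wassermann \cite{Wa} to detect non-exactness. For $s\in S\sqcup S^{-1}$, put $\sigma_s=(s_1,s_2)\in\Ga\times\Ga$. Let $\mathcal{E}\subseteq C^*_r(\Ga\times\Ga)$ be the finite-dimensional operator system spanned by the identity and the $\sigma_s$.

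\begin{theorem}\label{nolift}
Let $\Psi:\mathcal{E}\to\B(l^2(\Ga))$ be a linear map such that $\Psi(\sigma_s)-U(\sigma_s)$ is compact for all $s$. Then $\|\Psi\|_{cb}\geq3/\sqrt5>1$.
\end{theorem}

\begin{proof}
Let $Z=\sqcup G_n$, with the labelling inherited from $X$ and without the bridges. Define $v_s$ on $l^2(Z)$ by $v_s\delta_y=\delta_{ys^{-1}}$ if an edge of $Z$ with label $s^{-1}$ leaves $y$, and $v_s\delta_y=0$ otherwise. Consider
$$
A=\sum_sv_s\otimes\sigma_s\in\B(l^2(Z))\otimes_{\min}\mathcal{E}.
$$
The $\sigma_s$ generate a copy of $F$, so $\|A\|=\|\sum_sv_s\otimes\rho(s)\|$. The latter operator is the adjacency operator of a $6$-regular graph on $Z\times F$. This graph maps locally injectively to the Cayley tree of $F$, so it is a forest. Hence $\|A\|=2\sqrt5$.

With $g_y$ as in line \eqref{gy} for $(i,j)=(1,2)$, define unit vectors
$$
\zeta_n=|G_n|^{-1/2}\sum_{y\in G_n}\delta_y\otimes\delta_{g_y}.
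$$
As $U(\sigma_s)\delta_{g_y}=\delta_{g_{ys^{-1}}}$, we have $(\sum_sv_s\otimes U(\sigma_s))\zeta_n=6\zeta_n$. For any compact operator $K$ on $l^2(\Ga)$,
$$
\|(1\otimes K)\zeta_n\|^2=|G_n|^{-1}\sum_{y\in G_n}\|K\delta_{g_y}\|^2\to0.
$$
It follows that $6\leq\|(\mathrm{id}\otimes\Psi)(A)\|\leq2\sqrt5\,\|\Psi\|_{cb}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (i)]
The kernel of $f:\Ga\to F$ meets every conjugate of $F_1$ and $F_2$ trivially. It therefore acts freely on the Bass-Serre tree, and is free. Free groups are exact and exactness is preserved by group extensions \cite{KW}, so $\Ga$ is exact. It has (AO) by Theorem \ref{aothe}. It fails (AO$^+$) by Theorem \ref{nolift}, since unital completely positive maps are completely contractive. By Lemma \ref{isomlem} it also fails (S).
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
The map \eqref{aomap} is injective. Indeed, choose $g_n\in\Ga$ with $|g_n|\to\infty$ such that $g_no$ and $g_n^{-1}o$ converge to ends of $T$ with trivial stabilizers. This is possible because $T$ has uncountably many ends in each direction, while a non-trivial element fixes at most two ends. Each non-trivial element of $\Ga\times\Ga$ then fixes only finitely many $g_n$. So the vector states at $\delta_{g_n}$ converge to the canonical trace, which is faithful on $C^*_r(\Ga\times\Ga)$.

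We thus have an extension as in (i). An exact $C^*$-algebra is locally reflexive, and its quotient maps have unital completely positive liftings on finite-dimensional operator systems \cite[Chapter 9]{BO}. Theorem \ref{nolift} shows that the extension is not exact.

For (ii), condition (AO) and solidity follow from \cite{OzSolid}, because $\Ga$ is exact and has (AO). By \cite{DP}, a group is bi-exact if and only if its von Neumann algebra is. To see that $L\Ga$ is a factor, let $g\neq e$. As $\Ga$ is torsion-free, the $\delta_{g^n}$ form an infinite orthonormal set, which is fixed by the diagonal copy of the centralizer of $g$. By (AO) this centralizer is amenable. It therefore has infinite index, so the conjugacy class of $g$ is infinite.
\end{proof}

\begin{remark}
The same computation shows that the extension of $C^*_r(F)$ given by Theorem \ref{tempered} has no unital completely positive lifting. For this $F$, it recovers without random matrices the theorem of Haagerup and Thorbj{\o}rnsen \cite{HT} that $\operatorname{Ext}(C^*_r(F))$ is not a group.
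\end{remark}

The subgroup $H$ is not finitely generated, and our construction leaves the following open.

\begin{problem}
Is there a finitely presented exact group with (AO) that is not bi-exact?
\end{problem}

\section{Property (S) and Gromov monsters}\label{monsec}

Return to the labelling in Theorem \ref{osajda}. Let $\La$ be the group generated by its labels, subject to the relations read along closed paths in the $G_n$. The following theorem gives part (ii) of Theorem \ref{main}.

\begin{theorem}\label{monster}
The group $\La$ has property (S) and is not exact.
\end{theorem}

Non-exactness is due to Osajda \cite{Os}: the expander $(G_n)$ embeds isometrically in $\La$, so $\La$ does not have property A and is not exact \cite{OzExact}. For classical small cancellation groups, property (S) is due to Oyakawa \cite{Oy}. Our proof follows geodesics towards a point at infinity, and treats separately the points that lie in a limit of large relators.

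A \emph{relator} is the image $C$ of a label-preserving map from some $G_n$ to the Cayley graph of $\La$. These maps are isometric embeddings, and relators are convex \cite[Lemma 2.15]{GS}. Theorem \ref{osajda} shows that $\La$ acts freely on the set of relators, and that
\begin{equation}\label{piece}
\text{a reduced path in two distinct relators $C,C'$ has length less than $\gi(C)/24$.}
\end{equation}
Say that $C$ is \emph{long} for a geodesic if it contains a segment of that geodesic of length at least $\gi(C)/4$. By \eqref{piece}, at most one relator contains such a segment starting at a given vertex.

Order the generators and their inverses, and let $[x,y]$ be the geodesic from $x$ to $y$ with lexicographically least label. This choice is invariant under left translation. Moreover, the subpath of $[x,y]$ from $u$ to $v$ is $[u,v]$. If a relator $C$ contains an initial segment of $[x,y]$ of length at least $\gi(C)/4$, we denote it by $N(x,y)$.

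\begin{lemma}\label{bigon}
Let $\alpha$ and $\beta$ be distinct geodesics with the same endpoints and no other common vertex. There are decompositions $\alpha=\alpha_1\cdots\alpha_m$ and $\beta=\beta_1\cdots\beta_m$, and relators $C_i\supseteq\alpha_i\cup\beta_i$, such that $\alpha_i$ and $\beta_i$ have length greater than $\gi(C_i)/3$. The $C_i$ are the only relators that are long for $\alpha$ or $\beta$.
\end{lemma}

\begin{proof}
By \cite[Lemma 2.4]{GS}, $\alpha\beta^{-1}$ bounds a disc diagram whose faces are cycles in relators and whose interior arcs are pieces. In particular these arcs satisfy the bound in \eqref{piece}. A geodesic arc occupies at most half of the boundary of a face, so Strebel's classification of bigons \cite[Theorem 2.12]{GS} applies. It says that the diagram is a single face or a chain of faces. The boundary of the $i$th face consists of an arc $\alpha_i$ of $\alpha$, an arc $\beta_i$ of $\beta$, and at most two interior arcs. If $C_i$ is the corresponding relator, then $\alpha_i$ and $\beta_i$ both have length at least $(\frac12-\frac2{24})\gi(C_i)$.

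A segment of $\alpha$ lying in another relator $C$ cannot contain a whole $\alpha_i$, by \eqref{piece}. So it is covered by two consecutive $\alpha_i$, and has length less than $\gi(C)/12$. The same holds for $\beta$.
\end{proof}

We apply this lemma when one endpoint of $[x,y]$ is moved along an edge. The Cayley graph is bipartite, so the old and new geodesics differ in length by one. Extend the shorter by that edge. By the subpath property, the two paths then either coincide or differ by a single bigon as in Lemma \ref{bigon}, situated at the end that was moved.

\begin{lemma}\label{exit}
Let $C$ be a relator, $x\in C$ and $y\in\La$. Then $[x,y]$ begins with a segment in $C$ of length at least $d(x,y)-d(C,y)-\gi(C)/24$.
\end{lemma}

\begin{proof}
For $v\in C$, call the last vertex of $[v,y]$ in $C$ the \emph{exit} of $v$. Suppose that two adjacent vertices of $C$ have different exits $u$ and $u'$. Their geodesics then differ by a bigon that starts in $C$ and ends outside $C$. Let $i$ be least with $C_i\neq C$. By \eqref{piece}, the arcs $\alpha_i$ and $\beta_i$ reach the two exits after fewer than $\gi(C_i)/24$ steps. Hence $N(u,y)=N(u',y)=C_i$.

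As $C$ is connected, either there is only one exit, or all exits lie in a single relator $C'\neq C$. By convexity and \eqref{piece}, any two exits are at distance at most $\gi(C)/24$. A point of $C$ closest to $y$ is its own exit. So the exit of $x$ is within distance $d(C,y)+\gi(C)/24$ of $y$.
\end{proof}

Let $\partial\La$ be the compact space of non-principal ultrafilters on $\La$, with its action of $\La\times\La$. Once $z\in\partial\La$ is fixed, limits in $g$ are taken along $z$, and statements about $g$ are meant to hold on a member of $z$. A quantity is called \emph{bounded} if its limit is finite.

\begin{definition}\label{pardef}
A \emph{witness} for $z$ is a family of relators $C(g)$ such that $d(e,C(g))$ is bounded, $\gi(C(g))\to\infty$, and
$$
\lim_{g\to z}\frac{d(e,g)-d(C(g),g)}{\gi(C(g))}\geq\frac13.
$$
The point $z$ is \emph{parabolic} if it has a witness.
\end{definition}

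If $C(g)$ is a witness for $z$, then $agb^{-1}\mapsto aC(g)$ is a witness for $azb^{-1}$. In particular the set of parabolic points is invariant.

For $x,y\in\La$, the geodesics $[x,gy]$ converge to a ray $r_{x,y}(z)$. If $x$ or $y$ is moved along an edge, one of the following holds for the resulting bigon.
\begin{enumerate}[(a)]
\item It is absent, or starts at unbounded distance from $e$, or has bounded length. The two rays then eventually coincide.
\item It starts at bounded distance and has unbounded length, and $\gi(C_i)$ is bounded for each fixed $i$. Then each of $C_i$, $\alpha_i$ and $\beta_i$ is independent of $g$. The two rays eventually follow $\alpha_1\alpha_2\cdots$ and $\beta_1\beta_2\cdots$.
\item It starts at bounded distance, and there is a least $i$ with $\gi(C_i)\to\infty$. Then $\alpha_i$ and $\beta_i$ start at bounded distance from $e$, and $C_i$ is a witness for $z$.
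\end{enumerate}

\begin{lemma}\label{unique}
Any two witnesses for $z$ agree along $z$. Each is of the form $N(x,g)$ for some fixed $x\in\La$.
\end{lemma}

\begin{proof}
Let $C(g)$ be a witness. Some fixed $x$ belongs to $C(g)$. As $\frac13-\frac1{24}>\frac14$, Lemma \ref{exit} shows that $C(g)=N(x,g)$. It also shows that $x$ has the following property: $[x,g]$ has a segment in $C(g)$ that starts at bounded distance from $e$, and whose length divided by $\gi(C(g))$ has limit greater than $1/4$.

We claim that this property passes from any $x$ to its neighbours. The bigon now starts at bounded distance, so the claim is clear in case (a). In the other cases, let $\alpha$ be the side corresponding to $[x,g]$. Case (b) is impossible by \eqref{piece}, as the segment would contain a whole $\alpha_i$ with $C_i\neq C(g)$. In case (c), the overlap of the segment with $\alpha_i$ is as long as the shorter of the two, up to a bounded error. By \eqref{piece} we get $C_i=C(g)$, and $\beta_i$ supplies the required segment for the neighbour.

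The property therefore holds for $x=e$. Given two witnesses, we obtain two such segments of $[e,g]$, and the same overlap argument shows that the witnesses agree.
\end{proof}

Let $\Omega$ be the disjoint union of $\La$ and the set of relators. This is a free $\La$-set, and we let $\La\times\La$ act on it through the first coordinate. For non-parabolic $z$, define a sequence $\omega(z)$ of distinct points of $\Omega$ as follows. If infinitely many relators are long for $r_{e,e}(z)$, list them in the order in which the ray enters them. Otherwise list the vertices of the ray. As the ray depends continuously on $z$, this sequence is a Borel function of $z$.

\begin{lemma}\label{tails}
If $z$ is not parabolic and $\sigma\in\La\times\La$, then $\omega(\sigma z)$ and $\sigma\omega(z)$ agree after finitely many initial terms are deleted from each.
\end{lemma}

\begin{proof}
Case (c) never occurs. In cases (a) and (b), the lists of long relators for the two rays agree after deleting finitely many terms. This follows from Lemma \ref{bigon}, and from the fact that at most one long relator is entered at each vertex. So either all the rays $r_{x,y}(z)$ have infinite lists, any two of which have a common tail, or all have finite lists. In the latter situation case (b) never occurs, and any two of the rays eventually coincide. It remains to note that $r_{e,e}(azb^{-1})=a\,r_{a^{-1},b^{-1}}(z)$.
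\end{proof}

The last step is a convexity argument of the type introduced by Day.

\begin{proof}[Proof of Theorem \ref{monster}]
Let $(\mu_k)_{k\in\N}$ enumerate the following maps $\La\to\Prob(\Omega)$:
\begin{itemize}
\item the constant maps whose value is the uniform measure on a finite set;
\item the maps $g\mapsto\delta_{N(x,g)}$ for $x\in\La$, extended arbitrarily where $N(x,g)$ is undefined.
\end{itemize}
The set $Z_x$ of points for which $N(x,g)$ is a witness is closed. By Lemma \ref{unique}, the union of the $Z_x$ is the set of parabolic points.

Fix an enumeration of $\La$. For $j\geq1$ define a Borel function $k_j:\partial\La\to\N$ as follows. At a parabolic point $z$ it selects the map $\delta_{N(x,\cdot)}$, for the first $x$ with $z\in Z_x$. At any other point it selects the uniform measure on the first $j$ terms of $\omega(z)$. By Lemmas \ref{unique} and \ref{tails},
\begin{equation}\label{pointwise}
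\lim_{j\to\infty}\ \lim_{g\to z}\|\mu_{k_j(\sigma z)}(\sigma g)-\sigma\mu_{k_j(z)}(g)\|_1=0
\end{equation}
for all $\sigma$ and $z$.

Fix a finite set $E\subseteq\La\times\La$. For $\mu:\La\to\Prob(\Omega)$, define $f_\mu\in C(\partial\La)$ by
$$
f_\mu(z)=\sum_{\sigma\in E}\lim_{g\to z}\|\mu(\sigma g)-\sigma\mu(g)\|_1.
$$
We claim that $\inf_\mu\int f_\mu\,d\nu=0$ for every Radon probability measure $\nu$ on $\partial\La$. By dominated convergence, we may choose $j$ so that the inner limits in \eqref{pointwise} have small integral for $\sigma\in E$. By regularity, $k_j$ agrees with a continuous function $k:\partial\La\to\N$ outside a set of arbitrarily small measure for $\nu+\sum_{\sigma\in E}\sigma_*\nu$. Such a function is induced by a function $k:\La\to\N$ with finite range. Then $\mu(g)=\mu_{k(g)}(g)$ makes $\int f_\mu\,d\nu$ small, proving the claim.

The set of real continuous functions that dominate some $f_\mu$ is convex. A measure strictly separating it from $0$ would have to be positive, contradicting the claim. By the Hahn-Banach theorem, $\inf_\mu\|f_\mu\|_\infty=0$.

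Now exhaust $\La\times\La$ by increasing finite sets $E_n$. We obtain maps $\mu^{(n)}$ and numbers $R_n$ such that
$$
\|\mu^{(n)}(\sigma g)-\sigma\mu^{(n)}(g)\|_1<1/n\quad\text{whenever $\sigma\in E_n$ and $d(e,g)\geq R_n$.}
$$
We may assume that $R_{n+1}-R_n\geq n$. For $d(e,g)\geq R_1$, let $M(g)$ be the largest $n$ with $R_n\leq d(e,g)$, and put
$$
\mu(g)=\frac1{M(g)}\sum_{n=1}^{M(g)}\mu^{(n)}(g).
$$
Define $\mu$ arbitrarily at the remaining points. For fixed $\sigma$ we have $|M(\sigma g)-M(g)|\leq1$ outside a finite set. It follows that $\|\mu(\sigma g)-\sigma\mu(g)\|_1\to0$ as $g\to\infty$. Since $\Omega$ is a free $\La$-set, there is an equivariant map $\Omega\to\La$. Pushing $\mu$ forward along it gives property (S).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AO}
C.~A. Akemann and P.~A. Ostrand.
On a tensor product $C^*$-algebra associated with the free group on two generators.
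\emph{J. Math. Soc. Japan}, 27:589--599, 1975.

\bibitem{AGHR}
N.~Alon, J.~Grytczuk, M.~Ha{\l}uszczak, and O.~Riordan.
Nonrepetitive colorings of graphs.
\emph{Random Structures Algorithms}, 21:336--346, 2002.

\bibitem{AS}
N.~Alon and J.~Spencer.
\emph{The Probabilistic Method}.
Wiley, second edition, 2000.

\bibitem{AD}
C.~Anantharaman-Delaroche.
On tensor products of group $C^*$-algebras and related ideals.
Preprint, 2009.

\bibitem{BR}
J.~Bassi and F.~R\u{a}dulescu.
Separable boundaries for non-hyperbolic groups.
\emph{J. Operator Theory}, 87, 2022.

\bibitem{BO}
N.~Brown and N.~Ozawa.
\emph{$C^*$-Algebras and Finite-Dimensional Approximations}.
American Mathematical Society, 2008.

\bibitem{CS}
I.~Chifan and T.~Sinclair.
On the structural theory of II$_1$ factors of negatively curved groups.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 46:1--33, 2013.

\bibitem{DP}
C.~Ding and J.~Peterson.
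Biexact von Neumann algebras.
arXiv:2309.10161, 2023.

\bibitem{Di}
J.~Dixmier.
\emph{$C^*$-Algebras}.
North-Holland, 1977.

\bibitem{GS}
D.~Gruber and A.~Sisto.
Infinitely presented graphical small cancellation groups are acylindrically hyperbolic.
\emph{Ann. Inst. Fourier}, 68:2501--2552, 2018. Numbering as in arXiv:1408.4488.

\bibitem{Ha}
U.~Haagerup.
An example of a non nuclear $C^*$-algebra, which has the metric approximation property.
\emph{Invent. Math.}, 50:279--293, 1979.

\bibitem{HT}
U.~Haagerup and S.~Thorbj{\o}rnsen.
A new application of random matrices: $\operatorname{Ext}(C^*_{red}(F_2))$ is not a group.
\emph{Ann. of Math.}, 162:711--775, 2005.

\bibitem{Hi}
N.~Higson.
Counterexamples to the coarse Baum-Connes conjecture.
Preprint, 1999.

\bibitem{HG}
N.~Higson and E.~Guentner.
Group $C^*$-algebras and $K$-theory.
In \emph{Noncommutative Geometry}, Lecture Notes in Math. 1831, pages 137--251. Springer, 2004.

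\bibitem{Is}
Y.~Isono.
Examples of factors which have no Cartan subalgebras.
\emph{Trans. Amer. Math. Soc.}, 367:7917--7937, 2015.

\bibitem{KW}
E.~Kirchberg and S.~Wassermann.
Permanence properties of $C^*$-exact groups.
\emph{Doc. Math.}, 4:513--558, 1999.

\bibitem{LPS}
A.~Lubotzky, R.~Phillips, and P.~Sarnak.
Ramanujan graphs.
\emph{Combinatorica}, 8:261--277, 1988.

\bibitem{Os}
D.~Osajda.
Small cancellation labellings of some infinite graphs and applications.
\emph{Acta Math.}, 225:159--191, 2020.

\bibitem{Oy}
K.~Oyakawa.
Small cancellation groups are bi-exact.
Preprint, 2023.

\bibitem{OzExact}
N.~Ozawa.
Amenable actions and exactness for discrete groups.
\emph{C. R. Acad. Sci. Paris S\'er. I Math.}, 330:691--695, 2000.

\bibitem{OzSolid}
N.~Ozawa.
Solid von Neumann algebras.
\emph{Acta Math.}, 192:111--117, 2004.

\bibitem{OzKurosh}
N.~Ozawa.
A Kurosh-type theorem for type II$_1$ factors.
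\emph{Int. Math. Res. Not.}, Art. ID 97560, 2006.

\bibitem{OzEx}
N.~Ozawa.
An example of a solid von Neumann algebra.
\emph{Hokkaido Math. J.}, 38:557--561, 2009.

\bibitem{PV}
S.~Popa and S.~Vaes.
Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of hyperbolic groups.
\emph{J. Reine Angew. Math.}, 694:215--239, 2014.

\bibitem{Sa}
H.~Sako.
The class $\mathcal{S}$ as an ME invariant.
\emph{Int. Math. Res. Not.}, pages 2749--2759, 2009.

\bibitem{Sk}
G.~Skandalis.
Une notion de nucl\'earit\'e en $K$-th\'eorie (d'apr\`es J.~Cuntz).
\emph{$K$-Theory}, 1:549--573, 1988.

\bibitem{St}
J.~Stallings.
Topology of finite graphs.
\emph{Invent. Math.}, 71:551--565, 1983.

\bibitem{Wa}
S.~Wassermann.
On tensor products of certain group $C^*$-algebras.
\emph{J. Funct. Anal.}, 23:239--254, 1976.

\bibitem{WY}
R.~Willett and G.~Yu.
Higher index theory for certain expanders and Gromov monster groups I.
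\emph{Adv. Math.}, 229:1380--1416, 2012.

\end{thebibliography}

\end{document}
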